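# The endpoint Onsager theorem: $C^{1/3}$ Euler flows with prescribed dissipation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct weak solutions of the unforced three-dimensional Euler equations that are Hölder continuous with exponent exactly $1/3$ and dissipate energy. The local dissipation can be any bounded function compatible with bounded energy. This settles the endpoint case of Onsager's conjecture, including its strong form with the local energy inequality. For zero dissipation the same construction gives an $h$-principle with an exponent larger than $1/3$.

## 1. Introduction

Let $v$ be a bounded weak solution of
$$\partial_tv+\operatorname{div}(v\otimes v)+\nabla p=0,\qquad \operatorname{div}v=0\qquad\text{on }\mathbb R\times\mathbb T^3 .$$
Its *dissipation* is the distribution $D$ defined by
$$\partial_t\tfrac12|v|^2+\operatorname{div}\big((\tfrac12|v|^2+p)v\big)=-D. \tag{1.1}$$

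Onsager [17] predicted that dissipation is possible up to Hölder exponent $1/3$. Above this exponent energy is conserved [5, 10]. Following De Lellis and Székelyhidi [7], Isett constructed nonconservative solutions with every exponent below $1/5$ [13], and later with every exponent below $1/3$ [14]. Decreasing energy in that range was obtained in [1]. To our knowledge, the best further results are the following.

- **The endpoint.** Isett [15] reached the modulus of continuity $r^{1/3-B\sqrt{\log\log(1/r)/\log(1/r)}}$ and left the exponent $1/3$ open.
- **The local energy inequality $D\ge0$.** Dissipative Hölder solutions satisfying it were first constructed in [16]. The best range of exponents, due to De Lellis and Kwon [6], is below $1/7$. Giri, Kwon and Novack [11] reached all exponents below $1/3$ in $L^3$-based spaces.
- **Above $1/3$.** Convex integration reaches such Hölder exponents in the presence of a force [2]. Nonuniqueness for special unforced data has recently been obtained by instability methods [4].

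**Theorem 1.** *Let $D\in L^\infty(\mathbb R\times\mathbb T^3)$ satisfy $\sup_t\big|\int_0^t\int_{\mathbb T^3}D\big|<\infty$. Then there is a bounded weak solution $v\in C^{1/3}(\mathbb R\times\mathbb T^3)$ with dissipation $D$. It can be chosen arbitrarily close in $L^\infty_tH^{-1}_x$ to any divergence-free, mean-zero field $v_0$ that is bounded together with all its derivatives.*

Both hypotheses on $D$ are necessary. The first follows from the Duchon–Robert formula [9], and the second from boundedness of the energy. So Theorem 1 characterizes the dissipation of $C^{1/3}$ Euler flows. Taking $D>0$ gives a $C^{1/3}$ solution with a strict local energy inequality. Taking $D=D(t)$ shows that every bounded Lipschitz function is an energy profile, up to an additive constant.

**Theorem 2.** *There is $\sigma_0>0$ such that, for $D=0$, Theorem 1 holds with $v\in C^{1/3+\sigma_0}(\mathbb R\times\mathbb T^3)$.*

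### Outline

For an Euler–Reynolds flow with stress $R$, the product $\|\nabla v\|_\infty\|R\|_\infty$ bounds the energy flux. Even in the "ideal case" conjectured in [13], each step multiplies this bound by a constant, which excludes the endpoint. We construct a step that *halves* it, provided it is large compared with $\|D\|_\infty$.

The step adds two waves. The first is a shear flow whose direction changes rapidly in time (Section 4). It leaves a stress that does no work against the shear. The second is locally a steady Euler flow that carries such a stress across the shear (Section 5).

We use several known ideas:

- transported phases, material derivative estimates and averaging along the flow [13];
- an energy current in the relaxed system [6, 16];
- separation of directions in time [3, 12];
- absorption of errors by iteration, as in Källén [18];
- the rotation of squares [8];
- the commutator estimate of [5].

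## 2. The iteration

Write $D_t=\partial_t+v\cdot\nabla$, $(\nabla v)_{ij}=\partial_jv_i$ and $a\odot b=\frac12(a\otimes b+b\otimes a)$. Let $\mathbb P$ be the Leray projection, and let $\mathcal R$ be the usual symmetric inverse divergence, a multiplier of order $-1$.

A *relaxed solution* is a spatially periodic tuple $(v,p,R,e,\kappa)$ with $\operatorname{div}v=0$, $R$ symmetric, and
$$D_tv+\nabla p+\operatorname{div}R=0,\qquad D_te+R:\nabla v+\operatorname{div}\kappa=-D. \tag{2.1}$$
The scalar $e$ and the vector $\kappa$ need only be bounded. A constant may be added to $e$. The function $D$ is fixed throughout. Given the first equation, the second is equivalent to
$$\partial_t(\tfrac12|v|^2+e)+\operatorname{div}\big((\tfrac12|v|^2+e+p)v+Rv+\kappa\big)=-D. \tag{2.2}$$

In *units* $(\delta,\tau)$, velocity is measured by $\delta^{1/2}$, time by $\tau$ and length by $\delta^{1/2}\tau$. Thus $R,e,p$ are measured by $\delta$, $\kappa$ by $\delta^{3/2}$ and $D$ by $\delta/\tau$. A *word* is a composition of vector fields.

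A relaxed solution belongs to $\mathcal K(\delta,\tau)$ if, in these units:

- **(K1)** $|\nabla v|,|R|,|e|,|\kappa|\le1$;
- **(K2)** $|v(t,x)-v(t,y)|\le\lambda|x-y|^{2/5}$;
- **(K3)** every word of length at most $L$ in $D_t,\partial_i$, applied to $\nabla v$ or $R$, is bounded by $\lambda^{C_0}$.

**Proposition.** *There are constants $C_0,L,\lambda,C$ and $\rho\in(0,1)$ with the following property. Let a relaxed solution belong to $\mathcal K(\delta,\tau)$, with $\delta^{1/2}\tau\le1$ and $|D|\le\lambda^{-10}\delta/\tau$. Then $|D_tv|\le C\delta^{1/2}/\tau$, and there is a relaxed solution in $\mathcal K(\rho\delta,\rho\tau)\cap\mathcal K(\rho\delta/2,\rho\tau)$ whose velocity $v^+$ satisfies*
$$|v^+-v|\le C\delta^{1/2},\qquad v^+-v=\mathbb P\operatorname{div}Y,\quad |Y|\le C\delta\tau .$$

**Proof of Theorems 1 and 2.** Let a bar denote the spatial mean. Start from $v_0$, $p=0$ and
$$R=-\mathcal R\partial_tv_0-v_0\otimes v_0,\qquad e=-\tfrac12\overline{|v_0|^2}-\int_0^t\overline D,\qquad \kappa=-\nabla\Delta^{-1}(\partial_te+R:\nabla v_0+D).$$
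The last bracket has mean zero, so this is a relaxed solution. Fix $\delta_0$ large. The hypotheses of the Proposition then hold for every sufficiently small $\tau_0$.

Iterate with $\tau_q=\rho^q\tau_0$ and $\delta_q=\rho^q\delta_0$. The hypothesis on $D$ persists because $\delta_q/\tau_q$ is constant. If $D=0$ we may instead take $\delta_q=(\rho/2)^q\delta_0$.

The velocities converge uniformly, with $|v-v_q|\lesssim\delta_q^{1/2}$. The errors $R_q,e_q,\kappa_q$ tend to zero uniformly, and the mean-zero pressures converge in $L^\infty_tL^2_x$. Hence $v$ solves the Euler equations, and (2.2) gives (1.1). Also $\|v-v_0\|_{L^\infty H^{-1}}\lesssim\delta_0\tau_0$, which is as small as we wish.

Put $\ell_q=\delta_q^{1/2}\tau_q$. Since $|\nabla_{t,x}v_q|\lesssim1/\tau_q$, increments of $v$ over space-time distances in $[\ell_{q+1},\ell_q]$ are $O(\delta_q^{1/2})$. In the first case $\delta_q^{1/2}$ is a fixed multiple of $\ell_{q+1}^{1/3}$. In the second case it is a fixed multiple of $\ell_{q+1}^{1/3+\sigma_0}$, where
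$$\frac13+\sigma_0=\frac{\log(2/\rho)}{\log(2/\rho^3)}>\frac13.\qquad\square$$

The rest of the paper proves the Proposition, starting in units $(\delta,\tau)$.

## 3. Tools

### 3.1 Conventions

Parameters are chosen in the order $\gamma,C_0,L,\alpha,\beta,\lambda$, with $\gamma,\beta$ small and the others large. Put
$$h=\lambda^{-\gamma},\qquad a=h^{1/2},\qquad n_0=\lceil20/\gamma\rceil .$$
Constants in $\lesssim$ and $O(\cdot)$ never depend on $\lambda$, on the solution, or on the size of the rescaled torus.

We write $A\lessapprox B$ if $A\lesssim h^{-C}B$ with an absolute exponent $C$. Only finitely many such exponents occur, and we choose $\gamma$ so that every factor $h^{-C}$ is at most $\lambda^{0.0001}$. *Negligible* means $O(\lambda^{-5})$.

The multiplier $P_\Lambda$ has a smooth even symbol, supported in frequencies at most $\Lambda$ and equal to one up to $\Lambda/2$.

We use two kinds of derivative bounds.

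First, $f=O_m(A)$ means that every word in $D_t,\partial_i$ with at most $m$ letters $D_t$, applied to $f$, is $O(A)$. The constant may depend on the word.

Second, $f$ is *moderate* for a family of vector fields if all words of length at most $L'$ applied to $f$ are $O(\lambda^C)$, with $C$ independent of $L$ and $C_0$. Here $L'$ starts at $L+m_0$ and decreases during the proof. The total loss is bounded in terms of $\gamma$, and we fix $m_0$ so that always $L'\ge L$. For the family $\Lambda_t^{-1}(\partial_t+v\cdot\nabla)$, $\Lambda_x^{-1}\partial_i$ we say *$(v;\Lambda_t,\Lambda_x)$-moderate*.

Let $N_j$ be the largest supremum norm of a word of length $j$ applied to $f$. Landau's inequality along integral curves gives $N_j^2\le2N_{j-1}N_{j+1}$. This has two consequences.

- **(M1)** If $f$ is moderate and $|f|\lesssim A$, where $A$ is at least a fixed power of $\lambda$, then a word of length $j$ applied to $f$ is $O(A\lambda^{Cj/L})$. In particular, words of bounded length are $\lessapprox A$.
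- **(M2)** Products of moderate functions, and smooth functions of bounded moderate functions, are moderate. Moderateness persists when the vector fields are replaced by combinations of them with bounded moderate coefficients.

For (M2), expand the words and apply (M1). The lengths in each product add up to at most $L'$.

To estimate integral operators, let $D_t$ and $\partial_i$ act on all spatial points simultaneously. They pass under integrals, up to a divergence factor if the velocity is not solenoidal. A word applied to $x-y$ has the form $g(x)-g(y)$, where $\nabla g$ is a polynomial in words applied to $\nabla v$. So on a kernel $K(x-y)$, words produce only terms of size $|x-y|^j|\nabla^jK|$. This proves the following.

- **(M3)** If $\nabla v$ is moderate and $|\nabla v|\lesssim\Lambda_t$, then $P_\Lambda$, $\mathcal R(1-P_\Lambda)$ and $\nabla\Delta^{-1}(1-P_\Lambda)$ preserve moderateness. If $\nabla v,f=O_m(1)$, then $\nabla^je^{\sigma\Delta}f=O_m((1+\sigma)^{-j/2})$.

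### 3.2 Coarse-graining

Let $\langle\cdot\rangle$ denote averaging in $y$ against the kernel of $P_\Lambda$ centered at $x$, and put $\delta v=v(y)-P_\Lambda v(x)$. Averaging the momentum equation and (2.2) shows that the following is again a relaxed solution:
$$\begin{gathered}P_\Lambda v,\quad P_\Lambda p,\quad \langle R+\delta v\otimes\delta v\rangle,\quad\langle e+\tfrac12|\delta v|^2\rangle,\\ \big\langle\kappa+R\,\delta v+(p+e+\tfrac12|\delta v|^2)\delta v\big\rangle-\nabla\Delta^{-1}(1-P_\Lambda)D .\end{gathered}\tag{3.1}$$
Each term containing $\delta v$ vanishes if all its factors have frequencies at most $\Lambda/10$. These terms are therefore controlled by the high-frequency parts of their factors. They are unchanged by adding constants to $v$ and $p$.

### 3.3 Adding a material derivative to the stress

Shrink the units of time and length by a common factor $b$, where $h^3\le b\le1/\log\lambda$. This leaves the values of $v,R,e,\kappa$ unchanged. Conditions (K1) and (K2) give
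$$|v(x)-v(y)|\lesssim b\,\omega_0(|x-y|),\qquad\omega_0(r)=\min(r,\lambda^{6/5}r^{2/5}). \tag{3.2}$$
This bound persists when we add a bounded field with gradient $O(b)$. We call a relaxed solution *$m$-regular* if (3.2) holds, $\nabla v=O_m(b)$ and $R=O_m(1)$.

**Lemma 1.** *An $m$-regular solution satisfies $D_tv=O_m(b\lambda^2)$ and $v(x)-v(y)=O_m(b\,\omega_0(|x-y|))$.*

*Proof.* We have
$$D_tv=-\operatorname{div}R-\int_0^\infty\nabla\operatorname{div}\operatorname{div}e^{\sigma\Delta}(R+v\otimes v)\,d\sigma .$$
The terms with $R$ are $O_m(1)$ by (M3). So is the part $\sigma\le1$, since $\operatorname{div}\operatorname{div}(v\otimes v)=\operatorname{tr}(\nabla v)^2$. In the remaining part we may replace $v(y)$ by $v(y)-v(x)$.

Suppose the increment bound holds with $j$ material derivatives. Then the remaining part is
$$O_j\Big(b^2\int_1^\infty\sigma^{-3/2}\omega_0(\sqrt\sigma)^2\,d\sigma\Big)=O_j(b^2\lambda^2).$$
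Since $\min(r,\lambda^2)\le\omega_0(r)$, the increment bound follows with $j+1\le m$ material derivatives. Induction finishes the proof. $\square$

For $m=0$ this argument uses only a few spatial derivatives. It proves the bound on $D_tv$ in the Proposition. It also gives $|\nabla p|\le\lambda^C$ for every relaxed solution below.

Put $\mathcal LJ=D_tJ-J\cdot\nabla v$, so that $\operatorname{div}\mathcal LJ=D_t\operatorname{div}J$.

**Lemma 2.** *Let the solution be $m$-regular. For symmetric $Z$ put $z=-\mathbb P\operatorname{div}Z$. There are linear operators $\mathcal C[Z]$ and $\ell[Z]=\operatorname{div}\kappa[Z]$, and an operator $\Pi$ bilinear in $Z$ and $(Z,D_tZ)$, all acting at fixed time, with the following properties.*

*(a) If $Z=O_m(1)$, then $z,\mathcal C=O_m(1)$, $\ell,\Pi=O_{m-1}(1)$ and $\kappa[Z]=O_{m-1}(\lambda^3)$. The bounds on $z$ and $\mathcal C$ need only $R=O_{m-1}(1)$.*

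*(b) Suppose $\ell[Z]=D_te_2+\operatorname{div}\kappa_2$, and let $J$ be any vector field. Then the following is a relaxed solution, with a suitable pressure:*
$$\begin{aligned}v'&=v+z,\qquad R'=R+D_tZ+\mathcal C-z\otimes z,\\ e'&=e-Z:\nabla v-e_2-\operatorname{div}J-\tfrac12|z|^2,\\ \kappa'&=\kappa+\mathcal LJ-\kappa_2-R'z+\Pi-(e'+\tfrac12|z|^2)z .\end{aligned}\tag{3.3}$$

*Proof.* Work on $\mathbb R^3$. Write $Z=\int Z_y\,dy$, where $Z_y(x)=Z(x)\eta(x-y)$ and $\eta$ is a bump function of integral one. Put
$$z_y=-\mathbb P\operatorname{div}Z_y,\qquad u=v(x)-v(y),\qquad r=1+|x-y| .$$
The heat kernel formula for $\Delta^{-1}$ gives $z_y=O_m(r^{-4})$ and $\nabla_xz_y=O_m(r^{-5})$. Define
$$\mathcal C=-\int(2z_y\odot u+u\cdot\nabla Z_y)\,dy,\qquad \pi=\Delta^{-1}\operatorname{div}\operatorname{div}\Big(D_tZ-\int u\cdot\nabla Z_y\,dy\Big).$$
By Lemma 1, $\mathcal C=O_m(b\log\lambda)$. Writing $v=v(y)+u$ under the integrals, we find
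$$D_tz+z\cdot\nabla v=-\operatorname{div}(D_tZ+\mathcal C)+\nabla\pi .$$
This gives the momentum equation for $v',R'$.

By (M3), $\pi(x)-\pi(y)=O_{m-1}(1+\log r)$. Hence $\Pi=\int z_y(\pi(x)-\pi(y))\,dy$ is $O_{m-1}(1)$, and $\operatorname{div}\Pi=z\cdot\nabla\pi$. Multiplying the difference of the two momentum equations by $z$ gives
$$R':\nabla v'-R:\nabla v=D_t(Z:\nabla v)+\ell+(D_t+z\cdot\nabla)\tfrac12|z|^2+\operatorname{div}(R'z-\Pi),$$
where $\ell=\mathcal C:\nabla v-Z:D_t\nabla v-z\cdot\operatorname{div}R$. This proves (b).

It remains to construct $\kappa[Z]$. We have
$$\ell=-\operatorname{div}\int(\tfrac12|u|^2I+u\otimes u+R)z_y\,dy+\int f_y\,dy,$$
$$f_y=(u\otimes u+R):\nabla z_y-Z_y:D_t\nabla v-(u\cdot\nabla Z_y):\nabla v .$$
The first integrand is $O_m(\lambda^3r^{-16/5})$, which is integrable, and $f_y=O_{m-1}(\lambda^3r^{-21/5})$.

The field $B=(\partial_t+v(y)\cdot\nabla)v=-\operatorname{div}(u\otimes u+R)-\nabla p$ is solenoidal, and $z_y+\operatorname{div}Z_y$ is a decaying gradient. Integrating by parts,
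$$\int f_y\,dx=\int(z_y+\operatorname{div}Z_y)\cdot B\,dx=0 .$$

Let $\mu(y)=\int(x-y)f_y\,dx$ and $F=\int f_y\,dy+\operatorname{div}\mu$. If $H$ is the kernel of $\nabla e^{\sigma\Delta}$, then
$$\nabla e^{\sigma\Delta}F(x_0)=\iint\big[H(x_0-x)-H(x_0-y)+(x-y)\cdot\nabla H(x_0-y)\big]f_y(x)\,dx\,dy .$$
Fix $x-y$ and let $\sigma\ge1$. The bracket, and every word applied to it, has $L^1_y$ norm
$$\lesssim\sigma^{-1/2}\min(r/\sqrt\sigma,\,r^2/\sigma)\le\sigma^{-1.05}r^{1.1}.$$
Since $r^{1.1-21/5}$ is integrable, $-\mu-\int_0^\infty\nabla e^{\sigma\Delta}F\,d\sigma$ is $O_{m-1}(\lambda^3)$. Its divergence is $\int f_y\,dy$. $\square$

The loss $\lambda^3$ disappears when $Z$ oscillates in time. Suppose $Z$ depends on an additional time variable, which is set equal to $t$ at the end. Let $\mathcal I$ denote a primitive in that variable. Then in (b) we may take
$$e_2=\sum_{i<n_0}(-1)^i\,\mathcal I^{i+1}D_t^i\ell[Z],\qquad\kappa_2=(-\mathcal I)^{n_0}\mathcal L^{n_0}\kappa[Z]. \tag{3.4}$$
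Here $D_t$ and $\mathcal L$ do not act on the additional variable. The required identity is a telescoping sum.

### 3.4 Regularization

**Lemma 3.** *Let $m=L+m_0$. After shrinking the units of time and length by the factor $a$, the given solution can be replaced by an $m$-regular one with $b=a$. The velocity changes by a bounded field $\mathbb P\operatorname{div}Y$ with $|Y|\le\lambda$. Moreover, $e,\kappa$ differ negligibly from fields $e^0,\kappa^0=O_m(1)$ for which $D_te^0+R:\nabla v+\operatorname{div}\kappa^0$ is negligible.*

*Proof.* *Spatial derivatives.* Shrink the units by $b=\lambda^{-(C_0+20)/L}$. By Landau's inequality, words of length $j\le L$ applied to $\nabla v/b$ and $R$ are $O(\lambda^{-20j/L})$. So the parts of $v,R,p$ at frequencies above $1/20$ are $O(\lambda^{-20})$, while $\nabla p=O(\lambda^2)$.

Apply (3.1) with $\Lambda=1$. Then $e,\kappa$ stay bounded, and the kernel estimates of Section 3.1 preserve the bounds on words of length at most $L$. Material derivatives of the new $\nabla v$ and $R$ are band-limited. Hence the new solution is $L$-regular.

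*Material derivatives.* Suppose the solution is $j$-regular, with $j\ge L$. By Lemma 1, shrinking the units by $\lambda^{-2/L}$ gives $\nabla v=O_{j+1}(b)$. Let $\Phi_\sigma$ be the space-time flow of $D_t$. With $\epsilon=\lambda^{-10}$, put
$$Z=\int_0^\epsilon(1-\sigma/\epsilon)\,R\circ\Phi_\sigma\,d\sigma,\qquad\text{so that}\qquad R+D_tZ=\frac1\epsilon\int_0^\epsilon R\circ\Phi_\sigma\,d\sigma .$$
Then $Z$ is both $O_j(\epsilon)$ and $O_{j+1}(1)$, and $R+D_tZ$ is both $O_j(1)$ and $O_{j+1}(1/\epsilon)$.

Apply Lemma 2 with $e_2=0$, $J=0$ and $\kappa_2=\kappa[Z]$. Shrink the units by $\lambda^{-10/L}$. The result is $(j+1)$-regular, with bounded $e,\kappa$. For large $L$, the total factor after $m_0$ repetitions exceeds $a$. Shrink further until $b=a$.

*The energy equation.* Put $\mathcal Sf=\int\eta(\sigma)(P_1f)\circ\Phi_\sigma\,d\sigma$, where $\eta$ is a bump function of integral one. We use two facts.

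First, $f-\mathcal Sf=D_te_f+\operatorname{div}\kappa_f$, where $\kappa_f=\nabla\Delta^{-1}(1-P_1)f$ and $e_f$ is a weighted integral of $(P_1f)\circ\Phi_\sigma$. These operators are bounded on $L^\infty$ and preserve $O_m(1)$.

Second, $\mathcal S(D_te+\operatorname{div}\kappa)=D_t\mathcal Se+\operatorname{div}\tilde\kappa$, where $\tilde\kappa$ is the $\eta$-average of the pullbacks by $\Phi_\sigma$ of the vector field $P_1\kappa+P_1(ve)-vP_1e$. Both $\mathcal Se$ and $\tilde\kappa$ are $O_m(1)$, because $D_t$ and $\mathcal L$ fall on $\eta$.

Apply $\mathcal S$ to the energy equation. With $f=R:\nabla v$, take $e^0=\mathcal Se-e_f$ and $\kappa^0=\tilde\kappa-\kappa_f$. These solve the energy equation with $\mathcal SD$ in place of $D$. Subtracting the negligible fields $e_D,\kappa_D$ restores $D$. $\square$

### 3.5 Making an approximate solution exact

**Lemma 4.** *Let $(v,p,R,e,\kappa)$ be a relaxed solution with $|\nabla p|\le\lambda^C$ and $|D|\le\lambda^{-10}$. Let $\Lambda,\Lambda_t,\Lambda_x,\varepsilon\in[\lambda^{-2},\lambda^2]$ satisfy $\Lambda\lesssim\min(\Lambda_t,\Lambda_x)$ and $\varepsilon\Lambda_x\le\lambda^{-0.001}\Lambda_t$. Put $G=\Lambda_t/\Lambda$. Suppose that fields $w,q,\hat R,\hat e,\hat\kappa$ are given such that:*

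1. *$\nabla v,R$ are $(v;\Lambda_t,\lambda^{-1/20}\Lambda)$-moderate, and $w,q,\hat R,\hat e$ are $(v+w;\Lambda_t,\Lambda_x)$-moderate.*
2. *$|\nabla v|+|\nabla w|+\Lambda|w|\lesssim\Lambda_t$ and $|q|+(\Lambda_x/\Lambda)(|\hat R|+|\hat e|)\lessapprox G$.*
3. *$\operatorname{div}w$, and the residuals $f,r$ of $(v+w,p+q,\hat R,\hat e,\hat\kappa)$ in the two equations (2.1), are $O(\varepsilon\Lambda)$.*
4. *For $P=P_{\Lambda'}$ with $\Lambda/10\le\Lambda'\le40\Lambda$, the following are $O(\varepsilon)$:*
$$Pw,\qquad P(w\otimes w+qI+\hat R)-R,\qquad P(\tfrac12|w|^2+\hat e)-e,$$
$$P\big((\tfrac12|w|^2+\hat e+q)w+\hat Rw+\hat\kappa\big)-\kappa .$$

*Then there is a relaxed solution with*
$$|v^*-v-w|\lesssim\varepsilon,\qquad|R^*-\hat R|+|e^*-\hat e|+|\kappa^*-\hat\kappa|\lessapprox G^2\varepsilon .$$
*The fields $v^*-v-w$, $\nabla v^*$ and $R^*$ are $(v^*;\Lambda_t,\Lambda_x)$-moderate, and $v^*-v$ has no frequencies below $\Lambda/2$.*

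*Proof.* First apply (3.1) to the given solution. By condition 1, the high-frequency parts of $v,R,p$ are smaller than any required power of $\lambda$. By condition 4, those of $e,\kappa$ are $O(\varepsilon)$. Next subtract from $w$ the field
$$P_{40\Lambda}w+\nabla\Delta^{-1}(1-P_{40\Lambda})\operatorname{div}w ,$$
which is moderate and $O(\varepsilon)$.

Now $v,R$ have frequencies at most $2\Lambda$, and $w$ is solenoidal with frequencies at least $20\Lambda$. By (M1), $|f|+|r|\lessapprox G\varepsilon\Lambda$.

Let $\Delta_R,\Delta_e,\Delta_\kappa$ be the last three expressions in condition 4 with $P$ omitted. Write $P=P_\Lambda$ and $P'=P_{10\Lambda}$. Then
$$|P'\Delta_R|+|P'\Delta_e|\lessapprox G\varepsilon,\qquad|P'\Delta_\kappa|\lessapprox G^2\varepsilon .$$
Subtracting the equations for the given solution yields
$$\begin{aligned}f&=D_tw+w\cdot\nabla v+\operatorname{div}\Delta_R,\\ r+w\cdot f&=D_t\Delta_e+\Delta_R:\nabla v+\operatorname{div}\Delta_\kappa-w\cdot\operatorname{div}R .\end{aligned}$$

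Put $B=P'\Delta_R+\mathcal R(1-P')f$. Since $P'$ annihilates $D_tw+w\cdot\nabla v$, we have $\operatorname{div}B=f$. Also $|B|\lessapprox G\varepsilon$. Set $v^*=v+w$ and $R^*=\hat R-B$. The energy residual becomes
$$r^*=r-B:\nabla v^*=D_t\Delta_e+(\Delta_R-B):\nabla v+\operatorname{div}(\Delta_\kappa-Bw)-w\cdot\operatorname{div}R .$$
The first expression gives $|r^*|\lessapprox G^2\varepsilon\Lambda$. In the second, $P$ annihilates the second and fourth terms. Therefore the energy equation holds with
$$\begin{aligned}e^*&=\hat e-P\Delta_e,\\ \kappa^*&=\hat\kappa-\nabla\Delta^{-1}(1-P)r^*-P(\Delta_\kappa-Bw)-[P,v]P'\Delta_e+wP\Delta_e .\end{aligned}$$
The commutator $[P,v]$ has norm $O(G)$ on $L^\infty$, so the stated bounds hold. Moderateness follows from (M2) and (M3). $\square$

## 4. The first wave

We start from the solution and the units given by Lemma 3. In this section and the next, constants written $C,C_1,\dots$ are **independent of $\beta$**.

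We introduce a fast time $s\in\mathbb R/\mathbb Z$, eventually equal to $t/h$, and a phase $\theta\in\mathbb R/2\pi\mathbb Z$. Brackets $\langle\cdot\rangle$ now denote phase averages, and $\partial_\theta^{-1}$ is the mean-zero primitive.

### 4.1 Directions

Let $\bar k_j$ be a closed chain of unit vectors, spaced by the angle $\beta$, along the quarter circles $e_1\to e_2\to e_3\to e_1$. Choose times $s_j$ in cyclic order. Near $s_j$ use the variable $\varsigma=(s-s_j)/\epsilon_0$, with $\epsilon_0$ so small that the *windows* $|\varsigma|\le7$ are disjoint.

Between $s_{j-1}$ and $s_j$ the wave vector is $k=k_j$, an unknown close to $\bar k_j$. The wave will have a unit polarization $\xi\perp k$ and a leading profile
$$g_0=\sqrt2(\cos\vartheta\cos\theta+\sin\vartheta\cos2\theta),\qquad\langle g_0^2\rangle=1,\quad\langle g_0^3\rangle=\tfrac3{\sqrt2}\cos^2\vartheta\sin\vartheta .$$

We choose $\xi$ and $\vartheta$ smoothly in $s$, in the $k_j$, and in a parameter $c=(c_1,c_2)$. Here $c_1$ is a tracefree symmetric tensor, $c_2$ is a vector, and $c$ ranges over a ball of absolute radius. We require that in the $j$th window $\vartheta=0$ and $\xi=k_j\times k_{j+1}/|k_j\times k_{j+1}|$. We also require that, when all $k_j=\bar k_j$,
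$$\int_0^1(\xi\otimes\xi-\tfrac13I)\,ds=c_1,\qquad\int_0^1\langle g_0^3\rangle\,\xi\,ds=c_2. \tag{4.1}$$

To arrange this, consider the three intervals on which $\bar k_j$ is a coordinate vector. In each, let $\xi$ rest for time $(1-\epsilon)/9$ at each of three angles near $0,\pi/3,2\pi/3$ in the plane $k^\perp$, with a constant $\vartheta$ near zero. In the remaining time $\epsilon$, which contains all the windows, interpolate the angle and $\vartheta$ using cutoffs.

Regard the integrals in (4.1) as a function of the nine angles and the nine values of $\vartheta$. For $\epsilon=0$ this function vanishes at the reference values. It is a submersion there, since the tracefree tensors on the coordinate planes span all tracefree tensors and the nine directions span $\mathbb R^3$. The remaining time changes it by $O(\epsilon)$ in $C^2$, uniformly in $\beta$. For a small absolute $\epsilon$, the implicit function theorem gives (4.1).

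Put $\varrho_0=(\alpha^2+2e^0)^{1/2}$ and $c^0=(\mathring R/\varrho_0^2,\,2\kappa^0/\varrho_0^3)$, where $\mathring R$ is the tracefree part of $R$. Fix $\alpha$ so large that $c^0$ lies in the inner half of the ball.

### 4.2 Equations for the profile

The unknowns $Z=h\mathsf Z$ and $J=h\mathsf J$ depend on $(t,x,s)$ and have mean zero in $s$. Define $v',R',e',\kappa'$ by (3.3) and (3.4), with $\mathcal I=h\partial_s^{-1}$. For bounded $\mathsf Z$, both $\kappa_2$ and its divergence are negligible. In this subsection we omit $\kappa_2$ and use $e^0,\kappa^0$ in place of $e,\kappa$. Thus
$$R'=R+\partial_s\mathsf Z+O(h),\qquad e'=e^0+O(h),\qquad\kappa'=\kappa^0+\partial_s\mathsf J+O(h).$$

Let $\mathbf D=h^{-1}\partial_s+\partial_t+v'\cdot\nabla$, $A=\nabla v'$, $\mathbf n=k/|k|$ and $\mathbf m=\mathbf n\times\xi$. The wave has the form
$$w=U+\lambda^{-1}Wk^*,\qquad U=\varrho\,(g\xi+g_\perp\mathbf m),\qquad W=-\partial_\theta^{-1}\operatorname{div}U .$$
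Here $\varrho$ is independent of $\theta$, the profiles $g,g_\perp$ have mean zero, and $g$ is even in $\theta$. The vector $k^*$ is a smooth choice with $k^*\cdot k=1$. In the $j$th window we take it from the basis of $\xi^\perp$ dual to $k_j,k_{j+1}$.

The leading force on the wave is the mean-zero profile
$$F=\mathbf DU+AU+U\cdot\nabla U+W\partial_\theta U-\operatorname{div}\langle U\otimes U\rangle .$$
We balance it by a stress that includes a large constant traction along $\mathbf m$. This traction allows the small profile $g_\perp$ to cancel the work done by the stress at each value of $\theta$.

Let $\chi(s)$ be a cutoff that vanishes for $|\varsigma|\le4$ and equals one outside the sets $|\varsigma|<5$. Put
$$T=\chi h^{-2}\mathbf m-\partial_\theta^{-1}F,\qquad\hat T=h^{-2}\mathbf m-\partial_\theta^{-1}F .$$
Since $F=O(1/h)$, we have $\hat T\cdot\mathbf m\sim h^{-2}$. Let $\zeta$ be the unit vector in the direction of
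$$\xi-\chi\,\frac{\hat T\cdot\xi}{\hat T\cdot\mathbf m}\,\mathbf m .$$
With $\mathbf m_\zeta=\mathbf n\times\zeta$, define
$$S=\frac{2\,T\cdot\mathbf m_\zeta}{|k|}\,\mathbf m_\zeta\odot\mathbf n,\qquad q_1=\frac{T\cdot\mathbf n}{|k|}.$$
Then $(S+q_1I)k=T-(T\cdot\zeta)\zeta$. To make the stress positive, put
$$S^+=S+E\big(\mathbf m_*\otimes\mathbf m_*+10^{-6}(I-\zeta\otimes\zeta)\big),\qquad\Sigma=S^++(E_*-\operatorname{tr}S^+)\,\zeta\otimes\zeta. \tag{4.2}$$
The quantities in (4.2) are chosen as follows.

- $\mathbf m_*=\mathbf m_\zeta$, except that for $|\varsigma|<1$ it turns smoothly about $\xi$ between its two values. These differ by an angle close to $\beta$.
- $E=E(s)$ equals $C_1a$ for $|\varsigma|\le3$ and $C_2h^{-2}$ outside the sets $|\varsigma|<4$. In between, $\sqrt E$ is interpolated by a cutoff.
- $E_*=C_3h^{-2}$ is constant.

The constants $C_1,C_2,C_3$ are fixed below. They do not affect the leading terms of the solution.

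Write $u=\varrho g$ and $W^0=-\partial_\theta^{-1}\operatorname{div}(u\xi)$. Write also $\Phi=\partial_\theta^{-1}F\cdot\partial_\theta U$ and $\varpi=\partial_\theta g\,\partial_\theta^{-1}g$, so that $\langle\varpi\rangle=-\langle g^2\rangle$. We impose
$$\mathbf Dk_j+A^Tk_j=0,\qquad k_j|_{s=s_j}=k_j^0, \tag{4.3}$$
$$\varrho\,\mathbf Dg+\operatorname{div}\big((u^2-\langle u^2\rangle)\xi\big)+\partial_\theta(W^0u)=0\quad\text{for }|\varsigma|\le6, \tag{4.4}$$
$$h^{-2}\varrho\,\partial_\theta g_\perp=\chi\big(\Phi-\varpi\langle\Phi\rangle/\langle\varpi\rangle\big), \tag{4.5}$$
$$\begin{gathered}R'=\langle w\otimes w+\lambda^{-1}\Sigma\rangle\ \text{ modulo }I,\qquad e'+\tfrac12\alpha^2=\tfrac12\langle|w|^2\rangle,\\ \kappa'=\big\langle\tfrac12|w|^2w+\lambda^{-1}(q_1I+\Sigma)w\big\rangle .\end{gathered}\tag{4.6}$$

In (4.3), $k_j^0=\bar k_j+O(1/\lambda)$ is a constant vector with $\lambda k_j^0$ in the dual lattice of the torus. The equation is solved on the interval consisting of $[s_{j-1},s_j]$ and the two adjacent windows.

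In (4.6) we omit terms with a factor $\lambda^{-2}$. For $|\varsigma|\le4$, the profile $U$ is even and $W,S,q_1$ are odd, so the averages involving $k$ or $k^*$ through these three vanish. The right sides of (4.6) are therefore smooth across $s_j$.

**Lemma 5.** *Equations (4.3)–(4.6) have a solution up to errors $O(h^{n_0})$, of the form*
$$k_j=\bar k_j+h\mathsf k_j,\quad g=g_0+h\mathsf g,\quad g_\perp=h\mathsf g_\perp,\quad\varrho=\varrho_0+h\mathsf r,\quad c=c^0+h\mathsf c(t,x).$$
*The unknowns $\mathsf Z,\mathsf J,\mathsf k_j,\mathsf g,\mathsf g_\perp,\mathsf r,\mathsf c$ are bounded. All these bounds hold in the sense of $O_{L'}$, with any number of $s$ and $\theta$ derivatives.*

*Proof.* We write the system in the triangular form
$$X_i=\mathcal F_i(X_1,\dots,X_{i-1})+h\,\mathcal G_i(X), \tag{4.7}$$
taking the unknowns in the following order.

1. The parts of the first and third equations of (4.6) that have mean zero in $s$ determine $\mathsf Z$, taken tracefree, and $\mathsf J$. Their leading terms depend only on $\varrho_0,c^0$.
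2. Integrating (4.3) gives $\mathsf k_j=-(s-s_j)(\nabla v)^T\bar k_j+O(h)$.
3. In a window $g_0=\sqrt2\cos\theta$, so (4.4) prescribes $\partial_s\mathsf g$ with a known leading term. Integrate from $s_j$, and multiply by a cutoff that equals one for $|\varsigma|\le6$ and is supported in the window. This preserves evenness and mean zero.
4. Multiplying (4.5) by $h$ determines $\mathsf g_\perp$. Its leading term is known, because $hF=\partial_s(\varrho_0g_0\xi)+O(h)$, with the first term evaluated at $\bar k_j,c^0$.
5. The second equation of (4.6) holds at order zero. Dividing it by $h$ determines $\mathsf r$. Its leading part does not involve $\mathsf c$, because $\langle g_0^2\rangle=1$.
6. The $s$-averages of the first and third equations hold at order zero, by the choice of $c^0$. Dividing them by $h$ and using (4.1) determines $\mathsf c$.

The maps $\mathcal F_i,\mathcal G_i$ are finite compositions of smooth functions, derivatives, primitives, averages and the operators of Lemma 2. The terms with $\lambda^{-1}$ belong to $\mathcal G_i$, since $\lambda^{-1}\le h^4$. These maps are bounded and Lipschitz on bounded sets, uniformly for small $h$, with a loss of $O(n_0)$ derivatives.

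Start from zero and substitute repeatedly in (4.7), in the stated order. Each round gains a factor $h$ in the difference of successive iterates. After $n_0+O(1)$ rounds we have the lemma. The total loss of derivatives is $O(n_0^2)$. $\square$

We now check that the stress does almost no work. At $s=t/h$, equations (4.6) and the energy equation for $v'$ give
$$\langle F\cdot U\rangle=\mathbf D\tfrac12\langle|U|^2\rangle+\langle U\otimes U\rangle:A+\operatorname{div}\tfrac12\langle|U|^2U\rangle,\qquad|\langle F\cdot U\rangle|\lessapprox\lambda^{-1}. \tag{4.8}$$

Consider first $|\varsigma|\le6$. If $g_\perp$ were zero, (4.4) would give
$$F\cdot\xi=\mu_0u,\qquad\mu_0=\mathbf D\varrho/\varrho+\xi\cdot A\xi .$$
Then $\Phi$ would be a multiple of $\varpi$, and the right side of (4.5) would vanish. The equation for $\mathsf g_\perp$ is local in $s$, and its right side depends on $\mathsf g_\perp$ with a factor $h$. Repeated substitution shows that $g_\perp$ is negligible in this range. So $F\cdot\xi=\mu_0u$ up to a negligible error, and (4.8) gives $|\mu_0|\lessapprox\lambda^{-1}$. Hence $|T\cdot\xi|+|\zeta-\xi|\lessapprox\lambda^{-1}$.

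Where $\chi=1$ we have $T\cdot\zeta=0$ by definition. There $|T\cdot\partial_\theta U|\lessapprox\lambda^{-1}$ by (4.5) and (4.8), because $\langle\Phi\rangle=-\langle F\cdot U\rangle$.

In both ranges we conclude that
$$\big|F+\partial_\theta\big((\Sigma+q_1I)k\big)\big|+|\zeta\times\partial_\theta U|\lessapprox\lambda^{-1},\qquad\zeta\cdot\Sigma k=0. \tag{4.9}$$

### 4.3 Changing the wave vector

For $|\varsigma|\le1$ we use two phases $\theta=(\theta_1,\theta_2)$, with wave vectors $k^1=k_j$ and $k^2=k_{j+1}$. Let $k_1^*,k_2^*$ be the dual basis of $\xi^\perp$. Write $u^0$ for the even one-phase profile constructed above. We pass from $u^0(\theta_1)$ to $u^0(\theta_2)$ by a rearrangement.

Foliate $[0,\pi]^2$ by concentric squares. Let $\Psi_s$ slide every point along its square by the same fraction of the perimeter. The fraction goes smoothly from $0$ to $1/4$ and is constant near both ends of the interval. These maps preserve area, are uniformly bi-Lipschitz, and are affine on a bounded number of triangles. Choose the orientation so that the first component $\Psi^1_s$ goes from $\theta_1$ to $\theta_2$. Define
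$$u=u^0(\Psi^1_s),\qquad W=(\nabla_\theta\Psi_s)^{-1}\big(W^0(\Psi_s^1)e_1-h^{-1}\partial_s\Psi_s\big).$$

The field $W$ is tangent to the boundary of the square, since $W^0$ vanishes at $0$ and $\pi$. Extend $u$ and $W$ to $\mathbb T^2$ by reflection, as a scalar and a vector respectively. Then $u$ is even, Lipschitz and piecewise smooth, with the same moments as $u^0$. The field $W$ is odd and piecewise smooth, of size $O(1/h)$ in $L^\infty\cap BV$.

By a change of variables, the following hold in distributions, the second up to a negligible error:
$$\begin{gathered}\operatorname{div}(u\xi)+\operatorname{div}_\theta W=0,\\ \varrho\,\mathbf D(u/\varrho)+\operatorname{div}\big((u^2-\langle u^2\rangle)\xi\big)+\operatorname{div}_\theta(uW)=0 .\end{gathered}\tag{4.10}$$

Let a bar denote $P_M$ in $\theta$, with $M=\lambda^{0.4}$, and take
$$w=\bar u\,\xi+\lambda^{-1}\bar W^ik_i^* .$$
Each derivative in $\theta$ or $s$ costs at most a factor $M$. For $s$, this follows by pulling the convolution back to fixed triangles, since the vertices depend affinely on the fraction. Moreover $\nabla_\theta\bar u$ is bounded.

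**The force along $\xi$.** Put $\mathsf t=\overline{uW}-\bar u\bar W$. This commutator is an average of products of increments, so
$$\|\mathsf t\|_{L^\infty_\theta}\lessapprox M^{-1},\qquad\|\mathsf t\|_{L^1_\theta}\lessapprox M^{-2},\qquad\|\mathsf t\|_{L^3_\theta}\lessapprox M^{-4/3}.$$
Similarly $\overline{u^2}-\bar u^2=O(M^{-2})$. By (4.10), the $\xi$-component of the leading force is $\mu_0\bar u-\operatorname{div}_\theta\mathsf t+O(M^{-2})$.

We cancel its main term by adding the stress $2\lambda^{-1}\xi\odot\mathsf t^ik_i^*$. The leading work of this stress is $\mathsf t\cdot\nabla_\theta\bar u$, whose mean is $\lessapprox M^{-2}$. We cancel the mean-zero part of the work by the current
$$\hat\kappa=-\lambda^{-1}k_i^*\,\partial_{\theta_i}\Delta_\theta^{-1}(\mathsf t\cdot\nabla_\theta\bar u),\qquad|\hat\kappa|\lessapprox\lambda^{-1}M^{-4/3}\le\lambda^{-1.53}. \tag{4.11}$$
The bound uses $W^{1,3}(\mathbb T^2)\subset L^\infty$.

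**The moments.** The difference $u-\bar u$ is $O(M^{-1})$ in $L^\infty$ and $O(M^{-2})$ in $L^1$, and it has no frequencies below $M/2$. In $\langle u^{i-1}(u-\bar u)\rangle$ we may therefore replace $u^{i-1}$ by its high-frequency part, which is $O(M^{-1})$. Hence
$$d_i:=\langle u^i-\bar u^i\rangle=O(M^{-3}),\qquad i=2,3 .$$
By interpolation, $|\mathbf Dd_i|\lessapprox M^{-2}$. We restore the averages in (4.6) by taking $\hat e=d_2/2$ and adding the stress
$$\Big(d_2+\frac{d_3\,\bar u}{2\langle\bar u^2\rangle}\Big)\xi\otimes\xi .$$
Its divergence and its work are $\lessapprox M^{-2}$, because $\xi\cdot k^i=0$.

**The force across $\xi$.** By (4.3), $\mathbf D\xi$ is the projection $(A\xi)_\perp$ of $A\xi$ to $\xi^\perp$. So the rest of the leading force is
$$F_\perp=2\bar u\,(A\xi)_\perp+(\bar u^2-\langle\bar u^2\rangle)\,\xi\cdot\nabla\xi ,$$
up to negligible terms. Solve
$$\partial_{\theta_i}\big((S+q_1I)k^i\big)=-F_\perp$$
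one Fourier mode at a time. For the mode $p$, put $k_p=p_1k^1+p_2k^2$ and take $S$ proportional to $k_p\odot(\xi\times k_p)$. This agrees with the earlier definition for a single phase. The solutions $S,q_1$ are odd, so they do not change the averages. Define $\Sigma$ by (4.2).

We claim that
$$|S|\le Ca\qquad\text{for }|\varsigma|\le4, \tag{4.12}$$
with $C$ independent of $\beta$. In this range $\nabla\xi=O(h)$ and $|A|\le Ca$. Up to $O(h)$ in $H^1_\theta$, the force $F_\perp$ is therefore $\overline{\cos\Psi_s^1}$ times a vector of size at most $Ca$.

The map $\Psi_s$ commutes with the half-turn of the square. So $\cos\Psi^1_s$ changes sign under translation by $(\pi,\pi)$, and contains only modes with $p_1+p_2$ odd. For these modes $|k_p|\ge\frac12|p_1+p_2|$, and
$$\sum_{p_1+p_2\text{ odd}}|p|^{-2}(p_1+p_2)^{-2}<\infty .$$
Cauchy–Schwarz and the $H^1_\theta$ bound show that this part of $S$ is at most $Ca$. For the remainder use $|k_p|\gtrsim|p|$, which gives $O(h)=o(a)$. This proves (4.12).

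Everywhere $|S|\le Ch^{-2}$. We fix $C_1,C_2$ so that $|S|\le10^{-8}E$.

Near $|\varsigma|=1$ the one-phase and two-phase definitions differ negligibly. We join them with a cutoff.

### 4.4 Pauses

The second wave will have to be replaced at each time $t_*$ corresponding to $\varsigma=\pm2$. We switch off the transverse stress briefly around these times.

Let $\mathfrak c(t)\in[0,1]$ be a cutoff at scale $\lambda^{-0.9}$. It vanishes for $|t-t_*|\le\lambda^{-0.9}$ and equals one at distance at least $2\lambda^{-0.9}$ from every $t_*$. Choose
$$\omega=1-\mathfrak c^2+O(\lambda^{-0.05}),$$
supported within $\lambda^{-0.85}$ of the times $t_*$ and with $n_0+2$ vanishing moments around each. This is done by subtracting bumps at scale $\lambda^{-0.85}$. The first two compactly supported primitives of $\omega$ satisfy $\Omega=O(\lambda^{-0.9})$ and $\Omega_1=O(\lambda^{-1.75})$.

Put $B=(\operatorname{tr}S^+)\zeta\otimes\zeta-S^+$ and $U_*=\partial_\theta(Sk)$. Replace $\Sigma$ by $\Sigma+\omega B$, and add $\Omega U_*$ to $w$. The vector $U_*$ is perpendicular to both $k$ and $U$, and $\partial_\theta(Bk)=-U_*$. So the two new forces $\pm\omega U_*$ cancel, and the remaining changes to the force and the work are $\lessapprox\lambda^{-0.9}$.

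Up to errors $\lessapprox\lambda^{-1.8}$, the three averages in (4.6) change by
$$2\Omega\langle U\odot U_*\rangle+\lambda^{-1}\omega\langle B\rangle,\qquad0,\qquad\tfrac12\Omega\langle|U|^2U_*\rangle .$$
To match these changes, apply Lemma 2 to the solution $v'$, which is regular after shrinking the units by $h^2$. Take
$$Z=2\Omega_1\langle U\odot U_*\rangle+\lambda^{-1}\Omega\langle B\rangle,\qquad J=\tfrac12\Omega_1\langle|U|^2U_*\rangle .$$
Use (3.4) with $\mathcal I$ acting on $\Omega$ and $\Omega_1$. The vanishing moments keep the primitives compactly supported, so $\kappa_2$ is negligible. The terms $D_tZ$ and $\mathcal LJ$ produce the required changes. All other changes, including that of the velocity, are $\lessapprox\lambda^{-1.75}$. Call the resulting relaxed solution $v''$.

### 4.5 The exact solution

In each period, let $\phi_j$ be transported by $v'$ and equal to $k_j^0\cdot x$ at the time corresponding to $s_j$. By (4.3), $\nabla\phi_j-k_j=O(h^{n_0})$, with derivatives. Substitute $s=t/h$, and substitute $\lambda\phi_j$ for the corresponding phase variable.

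Take $\hat R=\lambda^{-1}(\Sigma+\omega B)$ plus the two small stresses of Section 4.3. Take $\hat e,\hat\kappa$ from that section, and zero elsewhere. Take $q=\lambda^{-1}q_1$ plus the phase-independent function that makes the traces in (4.6) agree. We apply Lemma 4 to the solution $v''$, after adding $\alpha^2/2$ to its $e$, with
$$\Lambda=c_\beta\lambda,\qquad\Lambda_t=\lambda,\qquad\Lambda_x=\lambda^{1.41},\qquad\varepsilon=\lambda^{-1.52},$$
where $c_\beta$ is a small constant.

*Conditions 1 and 2.* On profiles, the new material derivative acts as $\mathbf D+w\cdot\nabla_x+W\cdot\nabla_\theta$, up to small terms. It costs at most $O(\lambda^{0.9})$, and a spatial derivative costs $O(\lambda M)$. The size bounds follow from the formulas above.

*Condition 3.* The terms of order $\lambda$ vanish because the leading profile is perpendicular to the wave vectors. The terms of order one cancel by (4.9) and Sections 4.3 and 4.4, up to errors $\lessapprox\lambda^{-0.8}$. Every other term has a factor $\lambda^{-1}$ and at most one factor $M$. So the residuals are $\lessapprox\lambda^{-0.6}$.

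*Condition 4.* Every nonzero mode has local frequency at least $80\Lambda$. By repeated integration by parts, $P$ replaces a profile by its phase average, up to a negligible error. The averages match up to errors $\lessapprox\lambda^{-1.75}$.

Let $(v_1,p_1,R_1,e_1,\kappa_1)$ be the resulting relaxed solution. We pass to *fine units*, with time unit $\lambda^{-1}$, length unit $\lambda^{-3/2}$ and velocity unit $\lambda^{-1/2}$. The value of $D$ is unchanged. Put $\nu=\lambda^{-0.09}$. After adding a constant to $e_1$, we have
$$\nabla v_1=\zeta\otimes N+O(\nu),\qquad N\perp\zeta,\qquad|N|\le C, \tag{4.13}$$
$$\big|R_1-\mathfrak c^2S^+-(E_*-\mathfrak c^2\operatorname{tr}S^+)\zeta\otimes\zeta\big|+|e_1-\tfrac12E_*|+|\kappa_1|\lessapprox\lambda^{-0.02}. \tag{4.14}$$
Here $N=(\zeta\cdot\partial_\theta U)k$ for one phase, and $N=\partial_{\theta_i}\bar u\,k^i$ for two phases.

The fields $\nabla v_1,R_1$ are $(v_1;1,\nu)$-moderate. The fields $\zeta,N,S^+/E,\sqrt E,\mathfrak c,k_j$ are $(v_1;\nu,\nu)$-moderate. Thus $v_1$ is locally an almost constant shear with an almost constant stress.

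## 5. The second wave

We work in fine units, with $D_t=\partial_t+v_1\cdot\nabla$. The times $t_*$ divide the time axis into two kinds of intervals. To each we assign a phase $\phi$ with gradient close to $k$, a frequency $\mu$ and an integer $Q\ge4$.

| Interval | Phase $\phi$ and vector $k$ | $\mu$ | $Q$ |
|---|---|---|---|
| Transition, $\lvert\varsigma\rvert\le2$ in window $j$ | $\phi_j$, $k_j$ | $a^{-1/2}$ | $\lceil40\mu/h\rceil$ |
| Ordinary, between two transitions | those of the first wave | $h$ | $4$ |

Put $\varphi_0=\mu\phi$ and $\mathbf k_0=\mu k$. Adjust $\mu$ by a factor $1+o(1)$ so that $\varphi_0/Q$ is an integer multiple of the corresponding phase of the first wave. It is then well defined modulo $2\pi$. The first wave is perpendicular to $k$ up to $\lessapprox\lambda^{-0.9}$ in the old units, so $|D_t\varphi_0|\lessapprox\lambda^{-0.4}$.

We have $\mathbf k_0\perp\zeta$ and $\mu\sqrt E\le C$. Also
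$$N=\sigma\mathbf k_0+N',\qquad|\sigma|\le C/\mu ,$$
where $N'=0$ on ordinary intervals. On transitions, $N'$ is a bounded multiple of $k_{j+1}-k_j$, so $|N'|\le C\beta$.

### 5.1 Local phases

Let $T_0=\lambda^{0.01}$. Take a quadratic partition of unity in time at scale $T_0$. For each time piece, take a quadratic partition in space into cubes of side comparable to $T_0^2$, and transport it by $v_1$. Color the resulting patches with $16$ colors so that patches of one color are separated.

To each color assign three angles close to $0,\pi/3,2\pi/3$. This gives $\vartheta_1,\dots,\vartheta_{48}$, and we put $\vartheta_0=0$. By Borel–Cantelli, we can fix these angles once and for all so that
$$\Big|\sum_lp_le^{i\vartheta_l}\Big|\gtrsim|p|^{-50}\qquad\text{for all }p\in\mathbb Z^{49}\setminus\{0\}. \tag{5.1}$$

Let $\mathbf k_l$ be the rotation of $\mathbf k_0$ about $\zeta$ by $\vartheta_l$, and let $\mathbf m_l=\zeta\times\mathbf k_l/|\mathbf k_l|$. For $l\ge1$, let $\eta_l$ be the sum of the cutoffs having the color of $l$. On each such patch, let $\varphi_l$ be transported by $v_1$, with linear initial data whose gradient is the value of $\mathbf k_l$ at the center.

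On a patch, (4.13) gives $\nabla v_1=A_0+O(\nu T_0^2)$, where $A_0$ is constant and $A_0^2=0$. Moreover $A_0^T$ annihilates the initial phase gradients. By Duhamel's formula, the flow map and its inverse have gradients $O(T_0)$. By induction, their $j$th derivatives are $\lessapprox T_0(h^{-1}T_0^3\nu)^{j-1}$. Hence
$$|\nabla\varphi_l-\mathbf k_l|\lessapprox\nu T_0^4=\lambda^{-0.05}, \tag{5.2}$$
and each spatial derivative of $\eta_l$ or $\nabla\varphi_l$ gains a factor $\lambda^{-0.01}$. Also $D_t\eta_l=O(\lambda^{-0.01})$.

For small $\beta$, (4.2) shows that $S^+/E-\mathbf m_0\otimes\mathbf m_0$ is within $2\cdot10^{-8}$ of $10^{-6}$ times the identity of $\zeta^\perp$. So for each color there are smooth coefficients $\gamma_l\in[10^{-4},10^{-3}]$ with
$$S^+=E\Big(\mathbf m_0\otimes\mathbf m_0+\sum_{l\text{ of that color}}\gamma_l^2\,\mathbf m_l\otimes\mathbf m_l\Big).$$

### 5.2 A steady flow in a shear

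Let $y_0\in\mathbb R/2\pi Q\mathbb Z$ and $y_1,\dots,y_{48}\in\mathbb R/2\pi\mathbb Z$. Brackets now denote averages in $y$, and $\nabla_y=\sum_l\mathbf k_l\partial_{y_l}$. All coefficients are treated as constants in this subsection. Put
$$\hat\psi=\sin y_0+\sum_{l\ge1}\eta_l\gamma_l\sin y_l,\qquad\psi=\frac{\sqrt{2E}}{|\mathbf k_0|}\hat\psi,\qquad V=\zeta\times\nabla_y\psi .$$
Then $\langle V\otimes V\rangle=S^+$. Since all $\mathbf k_l$ have the same length,
$$V\cdot\nabla_yV=\tfrac12\nabla_y\big(|V|^2+|\mathbf k_0|^2\psi^2\big).$$

The first mode is dominant, so streamlines of $V$ stay within a bounded range of $y_0$. This gives a first integral close to $y_0$. Let $H$ be smooth and odd, with $H=1$ on $[\frac12,\infty)$. Define
$$\Theta=j\pi+\tfrac\pi2H\big((-1)^j\hat\psi\big)\qquad\text{for }|y_0-j\pi|\le\tfrac\pi2 .$$
Since $|\hat\psi-\sin y_0|<0.1$, adjacent formulas give the same constant near their common boundary. Thus $\Theta$ is smooth, $X=\Theta-y_0$ is periodic, and $V\cdot\nabla_y\Theta=0$.

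Let $\tilde{\mathfrak c}(t)$ be a cutoff at the same scale as $\mathfrak c$. It equals one on the support of $\mathfrak c$ and vanishes near each $t_*$. Define
$$w=\mathfrak cV+\Big(\tilde{\mathfrak c}\sigma X+\sqrt2\,d\,\sin\frac{y_0+\tilde{\mathfrak c}X}{Q}\Big)\zeta, \tag{5.3}$$
$$d^2=E_*-\mathfrak c^2\operatorname{tr}S^+-\tilde{\mathfrak c}^2\sigma^2\langle X^2\rangle .$$
Since $|\sigma|\le C/h$, we can fix $C_3$ so that $d^2\ge E_*/2$. Let $q$ be the mean-zero part of $-\frac12\mathfrak c^2(|V|^2+|\mathbf k_0|^2\psi^2)$.

Put $\mathbf b=N'\times\zeta$ and $\mathcal H(\Theta)=\sigma\Theta+\sqrt2\,d\sin(\Theta/Q)$. Where $\mathfrak c\ne0$ we have
$$N+\nabla_y(w\cdot\zeta)=N'+\nabla_y\mathcal H(\Theta).$$
Define $\hat R=-2\mathfrak c\psi\,\zeta\odot\mathbf b$. Since $V\cdot N'=\mathbf b\cdot\nabla_y\psi$, we obtain
$$\operatorname{div}_yw=0,\qquad w\cdot\nabla_yw+(w\cdot N)\zeta+\nabla_yq+\operatorname{div}_y\hat R=0, \tag{5.4}$$
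$$\hat R:(\zeta\otimes N+\nabla_yw)=-\mathfrak c\,\psi\,\mathbf b\cdot\nabla_y\mathcal H(\Theta). \tag{5.5}$$

The right side of (5.5) is a divergence. To see this, let $\epsilon\in\{0,1/Q\}$, and put
$$z=-e^{i\pi\epsilon},\qquad I(r)=\frac\pi2\int_{-\infty}^rr'\,e^{i\pi\epsilon H(r')/2}H'(r')\,dr' .$$
On the $j$th strip, the function
$$z^j\Big(I\big((-1)^j\hat\psi\big)+\frac{I(\infty)}{z-1}\Big)$$
has gradient $\hat\psi\,e^{i\epsilon\Theta}\nabla_y\Theta$. These functions match smoothly across the strips and are periodic. They are uniformly bounded, because $|z-1|\ge1$.

Taking real parts and using $|\sigma|+d/Q\le C/\mu$, we obtain a mean-zero function $\Gamma$ with
$$\nabla_y\Gamma=\psi\,\nabla_y\mathcal H(\Theta),\qquad|\Gamma|\le C\sqrt E/\mu^2 .$$
Set $\hat\kappa=\mathfrak c\,\Gamma\mathbf b$ and $\hat e=0$. Then $\operatorname{div}_y\hat\kappa$ cancels (5.5).

On ordinary intervals $\hat R$ and $\hat\kappa$ vanish. On transitions $E=C_1a$ and $\mu\sim a^{-1/2}$. So in all cases
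$$|\nabla_yw|\le C,\qquad|\hat R|\le C\beta a,\qquad|\hat\kappa|\le C\beta a^{3/2}. \tag{5.6}$$
The factor $\beta$ here is the gain in the iteration.

**Averages.** First average over the shifts $y_0\mapsto y_0+2\pi j$, which fix $\psi,V,X$. Since $Q\ge4$, this removes the first and third powers of the sine in (5.3), and replaces its square by $1/2$. Then use two symmetries:

- under $y\mapsto-y$, the functions $\psi,X$ are odd and $V$ is even;
- under $y\mapsto(\pi,\dots,\pi)-y$, the functions $V,X$ are odd and $\psi$ is even.

We obtain
$$\begin{gathered}\langle w\rangle=0,\qquad\langle|w|^2\rangle=E_*,\qquad\big\langle(\tfrac12|w|^2+q)w+\hat Rw+\hat\kappa\big\rangle=0,\\ \langle w\otimes w+qI+\hat R\rangle=\mathfrak c^2S^++(E_*-\mathfrak c^2\operatorname{tr}S^+)\,\zeta\otimes\zeta .\end{gathered}\tag{5.7}$$

**Joining the intervals.** Near $t_*$ we have $\mathfrak c=\tilde{\mathfrak c}=0$, and (5.3) reduces to $\sqrt{2E_*}\sin(y_0/Q)\zeta$. We join the two adjacent waves by
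$$w=\sqrt{2E_*}\,\big(\cos\vartheta(t)\,\sin(y_0/Q)+\sin\vartheta(t)\,\sin(y_0'/Q')\big)\zeta ,$$
where $\vartheta$ goes from $0$ to $\pi/2$ at the scale of the pause. Both wave vectors are perpendicular to $\zeta$, so (5.4) and (5.7) still hold, with $q,\hat R,\hat\kappa$ equal to zero. The two frequencies are close to $h/4$ and $h/40$. Every nontrivial combination of at most three of them therefore has size $\gtrsim h$.

### 5.3 Proof of the Proposition

Substitute $y_l=\varphi_l(t,x)$. We apply Lemma 4 to $v_1$, with
$$\Lambda=\lambda^{-0.001},\qquad\Lambda_t=1,\qquad\Lambda_x=a^{-1/2},\qquad\varepsilon=\lambda^{-0.007}.$$

*Conditions 1 and 2.* The profiles are moderate for the family $D_t$, $\lambda^{0.005}\partial_{x_i}$, $\partial_{y_l}$. On them, the new material derivative acts as
$$D_t+w\cdot\nabla_x+\sum_l(D_t\varphi_l+w\cdot\nabla\varphi_l)\,\partial_{y_l}.$$
Its coefficients in this family are moderate. They are bounded, by (5.2) and because $|w|\lesssim1/h$, $\zeta\cdot\mathbf k_l=0$ and $\mu|V|\le C$. The same holds for $\Lambda_x^{-1}\partial_i$. So (M2) applies. The size bounds follow from (5.6).

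*Condition 3.* The identities of Section 5.2 cancel the leading terms. What remains comes from derivatives of the coefficients, from $D_t\varphi_0$, from the errors in (4.13) and (5.2), from $\operatorname{div}R_1$, and from $D$. All of these are $\lessapprox\lambda^{-0.01}$.

*Condition 4.* Up to a negligible tail, the kernel of $P$ is supported in a ball of radius $\lambda^{0.002}$. Such a ball meets at most one patch of each color. On it, freeze the coefficients and replace the phases by linear functions with gradients $\mathbf k_l$. The error is $\lessapprox\lambda^{-0.008}$.

Expand the frozen profile in modes $p\in Q^{-1}\mathbb Z\times\mathbb Z^{48}$. By smoothness in $y$, the modes with $|p|>1/h$ are negligible. By (5.1), every other nonzero mode has frequency at least an absolute power of $h$. This exceeds $40\Lambda$, so $P$ annihilates the mode. Only the average in $y$ remains, and it matches $R_1,e_1,\kappa_1$ by (5.7) and (4.14).

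Lemma 4 gives a relaxed solution $v^+$, with corrections $\lessapprox\lambda^{-0.005}$. For large $\lambda$, (5.6) yields
$$|\nabla v^+|\le C_*,\qquad|R^+|+|e^+|\le C\beta a,\qquad|\kappa^+|\le C\beta a^{3/2}, \tag{5.8}$$
where $C$ and $C_*\ge1$ are independent of $\beta$.

The fine units are $(\delta/\lambda,\,a\tau/\lambda)$. Put
$$\rho=\frac{a}{C_*\lambda}.$$
In fine units, $\rho\tau$ equals $1/C_*$ and $\rho\delta$ equals $a/C_*$. We check the three conditions for both classes in the Proposition.

**(K1)** follows from (5.8) once $\beta$ is small enough.

**(K3).** The fields $\nabla v^+,R^+$ are $(v^+;1,a^{-1/2})$-moderate, and the new length unit is comparable to $a^{1/2}$. So words of length at most $L$ are $O(\lambda^{C})$, with $C$ independent of $L$ and $C_0$. We take $C_0=C+1$.

**(K2).** In the original units $(\delta,\tau)$ we have $|v^+-v|\lesssim1$ and $|\nabla(v^+-v)|\le2/\rho$. The $C^{2/5}$ seminorm of $v^+$ is therefore at most $\lambda+O(\rho^{-2/5})\le2\lambda$. Passing to either set of new units multiplies it by at most $2\rho^{1/10}\le\frac12$.

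Finally, every change of velocity was of one of two kinds. Either it was $-\mathbb P\operatorname{div}Z$ with $Z$ bounded, or it was a bounded solenoidal field with no frequencies below a fixed power of $\lambda$. Applying $\mathcal R$ to the second kind gives $v^+-v=\mathbb P\operatorname{div}Y$, with $|Y|$ bounded in terms of $\lambda$. This proves the Proposition, and with it Theorems 1 and 2. $\square$

## References

1. T. Buckmaster, C. De Lellis, L. Székelyhidi Jr., V. Vicol, *Onsager's conjecture for admissible weak solutions*, Comm. Pure Appl. Math. 72 (2019).
2. A. Bulut, M. K. Huynh, S. Palasek, *Convex integration above the Onsager exponent for the forced Euler equations*, preprint (2023).
3. A. Cheskidov, X. Luo, *Sharp nonuniqueness for the Navier–Stokes equations*, Invent. Math. 229 (2022).
4. M. P. Coiculescu, *Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$*, Parts I and II, arXiv:2610.30655 and arXiv:2611.10211. See also H. Choi, arXiv:2610.37653, and T. Y. Hou, X. Qin, P. Song, W. Zhang, arXiv:2610.40553.
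5. P. Constantin, W. E, E. Titi, *Onsager's conjecture on the energy conservation for solutions of Euler's equation*, Comm. Math. Phys. 165 (1994).
6. C. De Lellis, H. Kwon, *On nonuniqueness of Hölder continuous globally dissipative Euler flows*, Anal. PDE 15 (2022).
7. C. De Lellis, L. Székelyhidi Jr., *Dissipative continuous Euler flows*, Invent. Math. 193 (2013).
8. N. Depauw, *Non unicité des solutions bornées pour un champ de vecteurs BV en dehors d'un hyperplan*, C. R. Math. Acad. Sci. Paris 337 (2003).
9. J. Duchon, R. Robert, *Inertial energy dissipation for weak solutions of incompressible Euler and Navier–Stokes equations*, Nonlinearity 13 (2000).
10. G. Eyink, *Energy dissipation without viscosity in ideal hydrodynamics I*, Phys. D 78 (1994).
11. V. Giri, H. Kwon, M. Novack, *The $L^3$-based strong Onsager theorem*, Ann. of Math. 204 (2026).
12. V. Giri, R.-O. Radu, *The Onsager conjecture in 2D: a Newton–Nash iteration*, Invent. Math. 238 (2024).
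13. P. Isett, *Hölder continuous Euler flows in three dimensions with compact support in time*, arXiv:1211.4065.
14. P. Isett, *A proof of Onsager's conjecture*, Ann. of Math. 188 (2018).
15. P. Isett, *On the endpoint regularity in Onsager's conjecture*, Anal. PDE 17 (2024).
16. P. Isett, *Nonuniqueness and existence of continuous, globally dissipative Euler flows*, arXiv:1710.11186.
17. L. Onsager, *Statistical hydrodynamics*, Nuovo Cimento 6, Suppl. 2 (1949).
18. A. Källén, *Isometric embedding of a smooth compact manifold with a metric of low regularity*, Ark. Mat. 16 (1978).
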